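\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Fc{\mathcal{F}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}

\title{Densities of Multiparameter It\^o Integrals\\ with Measurable Volatility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the law of an It\^o integral over $[0,1]^d$ against a Brownian sheet, when all that is known about the volatility is that it is adapted and lies between two positive constants. For $d=1$, this law can be singular. We prove that for $d\geq2$, in every state dimension and for every ellipticity ratio, it has a H\"older continuous density with two--sided Gaussian bounds. For $d\geq3$, the density is of class $C^\gamma$ for all $\gamma<2(d-1)$, and this exponent is optimal. For $d=2$, we show that the exponent has to depend on the ellipticity ratio. We apply these results to systems of stochastic wave equations with merely Borel coefficients.
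\end{abstract}

\section{Introduction}

A stochastic integral with a non--degenerate integrand is built from Gaussian increments, and it is natural to expect that its law has a density. The question is most delicate when the integrand is only known to stay between two bounds. This is the situation in uncertain volatility models \cite{ALP}, in the theory of $G$--expectations \cite{Peng}, and for equations in non--divergence form with measurable coefficients \cite{Krylov}. With one time parameter, the expectation is wrong. Fabes and Kenig \cite{FK} constructed a uniformly elliptic diffusion on the line, with a continuous coefficient, whose law at a given time is singular (see also Martini \cite{Martini}). Shortly before the terminal time, the integrand knows the terminal value almost exactly, and it can use this knowledge to move mass at every scale.

\medskip
For integrals with several parameters, whose calculus was developed by Cairoli and Walsh \cite{CW}, densities have mainly been studied through Malliavin calculus. Nualart and Sanz \cite{NS} treated stochastic differential equations in the plane, and Carmona and Nualart \cite{CN} treated the stochastic wave equation, which is such an equation in characteristic coordinates. Gaussian bounds were later obtained by Kohatsu-Higa \cite{KH}, Dalang and Nualart \cite{DN} and Quer-Sardanyons \cite{QS}, and were used in \cite{DN} to determine which sets are hit by the solution. Absolute continuity by this route needs Lipschitz coefficients, and the Gaussian bounds need smooth ones.

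\medskip
A second line of research, initiated by Fournier and Printems \cite{FP}, was designed for rougher coefficients. It freezes the volatility on a short interval, and compares the process with a conditionally Gaussian one. The original requirement was H\"older continuity of order larger than $1/2$. Debussche and Romito \cite{DR} and Romito \cite{Romito} developed a version which covers any H\"older exponent, and Bally and Caramellino \cite{BC} reached a logarithmic modulus of continuity. Sanz-Sol\'e and S\"u{\ss} \cite{SS} applied the method to wave equations with Lipschitz coefficients. Freezing cannot work without a modulus of continuity, and by \cite{FK} some modulus is really needed in one parameter. Whether any regularity is needed in several parameters has, as far as we know, remained open.

\medskip
This paper shows that none is needed. Let $d\geq2$, and consider the $\R^m$--valued variable
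\[
\int_{[0,1]^d}\sigma_z\,W(dz)+\int_{[0,1]^d}\beta_z\,dz,\qquad aI\leq\sigma_z\sigma_z^\top\leq bI,\quad|\beta_z|\leq M,
\]
where $\sigma$ and $\beta$ are arbitrary progressively measurable fields and $a>0$. We prove that it has a density which lies between two multiples of Gaussian densities, and belongs to $C^\gamma(\R^m)$ for every $\gamma<\gamma_d$, where
\begin{equation}\label{eq:gamma}
\gamma_2:=\frac{4a}{a+b},\qquad\gamma_d:=2(d-1)\ \text{ for }d\geq3.
\end{equation}
No smallness of $b/a$ is assumed, and the estimates are uniform in $(\sigma,\beta)$.

\medskip
Our first step is an exact formula for the characteristic function. If the quadratic variation is put inside the exponential, one gets a martingale whatever the volatility may be. We remove the quadratic variation again by sampling it at the points of an independent Poisson process. After a cancellation, only the Pareto maximal points of the sample remain, and each of them contributes a factor of modulus less than one. In one parameter there is at most one maximal point. In several parameters their number grows with the frequency, and regularity follows from an estimate on its generating function.

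\medskip
We then show that the exponent $2(d-1)$ cannot be improved. The case $d=2$ turns out to be critical: a positive exponent is always available, but it must tend to zero with $a/b$. Finally, we construct solutions of systems of stochastic wave equations with bounded Borel coefficients, and obtain the same estimates for their densities.

\medskip
Section \ref{sec:model} describes the model, and Section \ref{sec:formula} establishes the formula. Regularity and Gaussian bounds are proved in Section \ref{sec:dens}, and the exponents are examined in Section \ref{sec:opt}. Section \ref{sec:wave} deals with the wave equation. Extensions and related work are discussed in Section \ref{sec:comp}, and three technical proofs are collected in the Appendix.

\section{The model}\label{sec:model}

\subsection{The stochastic basis}

Let $T:=[0,1]^d$, with the coordinatewise order, and let $\1:=(1,\dots,1)$. We write $[y,z]:=\prod_j[y_j,z_j]$ and $(y,z]:=\prod_j(y_j,z_j]$, and we denote Lebesgue measure by $|\cdot|$. A \emph{staircase} is a non--empty finite union of boxes $[0,z]$. The complement in $T$ of a finite union of boxes $(z,\1]$ is a staircase.

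On a complete probability space, let $(\Fc_z)_{z\in T}$ be an increasing family of complete $\sigma$--algebras. For $D\subset T$, let $\Fc_D$ be generated by the $\Fc_z$, $z\in D$. Let $W$ be an $\R^k$--valued white noise on $T$, such that $W([0,z])$ is $\Fc_z$--measurable and
\begin{equation}\label{eq:sheet}
\text{for every $z\in T$, the restriction of $W$ to $(z,\1]$ is independent of $\Fc_{T\setminus(z,\1]}$.}
\end{equation}
This is the usual notion of a Brownian sheet relative to a filtration. It holds for the natural filtration of $W$, possibly enlarged by an independent $\sigma$--algebra.

A field is \emph{progressive} if its restriction to $[0,z]\times\Omega$ is $\mathcal B([0,z])\otimes\Fc_z$--measurable for every $z$. It is \emph{simple} if, on each cell $(z,z']$ of a finite rectangular grid, it equals a bounded $\Fc_z$--measurable variable. A bounded progressive field is the limit in $L^2(dz\otimes d\P)$ of simple fields with the same bound. To see this, replace it on each dyadic cell by its average over the preceding cell in the diagonal direction, or by $0$ if there is none. Stochastic integrals are defined by isometry, as in \cite{CW}.

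\subsection{Volatility and drift}

Let $\sigma$ and $\beta$ be progressive fields with values in $\R^{m\times k}$ and $\R^m$, and set $A:=\sigma\sigma^\top$. Unless stated otherwise, we work under the following condition.

\begin{Assumption}\label{ass}
There are constants $0<a\leq b$ and $M\geq0$ such that $aI\leq A_z\leq bI$ and $|\beta_z|\leq M$.
\end{Assumption}

For a Borel set $V\subset T$, $z\in T$ and $\xi\in\mathbb C^m$, we define
\[
X(V):=\int_V\sigma_y\,W(dy)+\int_V\beta_y\,dy,\qquad X_z:=X([0,z]),\qquad q_z(\xi):=\tfrac12\,\xi\cdot A_z\xi-i\,\xi\cdot\beta_z,
\]
where the dot product is bilinear. Positive constants $c,C$ may change from line to line. They depend only on $d,m,a,b,M$ and on the exponents under consideration.

\begin{Remark}\label{rem:stable}
{\rm The setting is stable under two operations.

$(i)$ It is preserved if $\P$ is replaced by $\P[\,\cdot\,|E]$, where $E\in\Fc_0$ and $\P[E]>0$.

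$(ii)$ Let $(z,z']$ be a box of volume $v>0$. Equip it with the filtration $\Fc_{T\setminus(z,\1]}\vee\Fc_y$, $y\in[z,z']$, and with the noise $v^{-1/2}W$, and map it affinely onto $T$. Then \eqref{eq:sheet} still holds, since $(y,\1]\subset(z,\1]$. Hence $v^{-1/2}X((z,z'])$ is again of the form $X(T)$, with drift $v^{1/2}\beta$, and the new initial $\sigma$--algebra is $\Fc_{T\setminus(z,\1]}$.}
\end{Remark}

The next lemma is the only place where the martingale structure enters. Its proof is in the Appendix.

\begin{Lemma}\label{lem:mart}
Let $D$ be a staircase, $V\subset T\setminus D$ a Borel set, and $\xi\in\mathbb C^m$. Then
\[
\E\Big[\exp\Big(i\xi\cdot X(V)+\int_Vq_z(\xi)dz\Big)\,\Big|\,\Fc_D\Big]=1,\qquad\E\big[|X(V)|^2\,\big|\,\Fc_D\big]\leq C|V|.
\]
\end{Lemma}

Taking $D=\{0\}$ and $\xi$ purely imaginary, we get
\begin{equation}\label{eq:tail}
\P\big[|X(V)|\geq R\,|V|^{1/2}\big]\leq Ce^{-cR^2},\qquad R\geq0,\ |V|>0.
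\end{equation}
By Kolmogorov's criterion, $(X_z)$ has a version which is H\"older continuous of every order less than $1/2$. For a staircase $L$, we define $X(L)$ from this version by inclusion--exclusion. It is then jointly measurable in $\omega$ and in the corners of $L$.

\section{The characteristic function: a problem of Pareto maxima}\label{sec:formula}

\subsection{An exact formula}

Fix a staircase $D$, and let $U:=T\setminus D$. For a finite set $\pi\subset U$, put
\[
L(\pi):=D\cup\bigcup_{z\in\pi}[0,z].
\]
Let $\Pi$ be a Poisson process on $U$ with intensity $N>0$, independent of everything else. We denote by $\Pi^*$ the set of its maximal points and by $K$ their number, and we set $L:=L(\Pi)=L(\Pi^*)$.

An antichain $\pi$ is the set of maximal points of $\pi\cup\Pi$ exactly when $\Pi\subset L(\pi)$. The multivariate Mecke formula \cite[Theorem 4.4]{LP} therefore gives, for measurable $F\geq0$,
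\begin{equation}\label{eq:mecke}
\E\big[F(\Pi^*,\Pi\setminus\Pi^*)\big]=\sum_{n\geq0}\frac{N^n}{n!}\int_{\mathcal A_n}e^{-N|T\setminus L(\pi)|}\,\E\big[F(\pi,\Pi\cap L(\pi))\big]\,d\pi,
\end{equation}
where $\mathcal A_n\subset U^n$ is the set of $n$--tuples of pairwise incomparable points. In particular, given $\Pi^*$, the remaining points form a Poisson process with intensity $N$ on $L\setminus D$. We also recall that for every bounded Borel function $f$,
\begin{equation}\label{eq:pgf}
\E\Big[\prod_{z\in\Pi}\Big(1-\frac{f(z)}N\Big)\Big]=\exp\Big(-\int_Uf(z)dz\Big).
\end{equation}

\begin{Proposition}\label{prop:formula}
For every $N>0$, every $\xi\in\R^m$ and every bounded $\Fc_D$--measurable variable $Y$,
\begin{equation}\label{eq:formula}
\E\big[Ye^{i\xi\cdot X(U)}\big]=\E\Big[Ye^{i\xi\cdot X(L\setminus D)}\prod_{z\in\Pi^*}\Big(1-\frac{q_z(\xi)}N\Big)\Big].
\end{equation}
\end{Proposition}

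\begin{proof}
Write $\mathcal E(V):=\exp(i\xi\cdot X(V)+\int_Vq_z(\xi)dz)$ and $w_z:=1-q_z(\xi)/N$. These variables are uniformly bounded, which justifies the uses of Fubini's theorem below. Applying \eqref{eq:pgf} for fixed $\omega$, we have
\[
\E\big[Ye^{i\xi\cdot X(U)}\big]=\E\Big[Y\mathcal E(U)\prod_{z\in\Pi}w_z\Big].
\]
Now fix $\Pi$. We have $\mathcal E(U)=\mathcal E(L\setminus D)\,\mathcal E(T\setminus L)$, and the variables $Y$, $\mathcal E(L\setminus D)$ and $w_z$, $z\in\Pi$, are $\Fc_L$--measurable. By Lemma \ref{lem:mart}, we may thus replace $\mathcal E(U)$ by $\mathcal E(L\setminus D)$.

Finally, fix $\omega$ and $\Pi^*$, and integrate over the non--maximal points. By \eqref{eq:mecke} and \eqref{eq:pgf}, the product of their factors $w_z$ has expectation $\exp(-\int_{L\setminus D}q_z(\xi)dz)$. This cancels the integral in $\mathcal E(L\setminus D)$, and \eqref{eq:formula} follows.
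\end{proof}

\subsection{The number of maximal points}

Take $D=\{0\}$, so that $\Pi$ is a Poisson process on the whole cube, and let
\[
G(N,\rho):=\E\big[\rho^K\big].
\]
Comparing the series \eqref{eq:mecke} for the intensities $N$ and $(1-\theta)N$, we see that
\begin{equation}\label{eq:tilt}
\E\big[\rho^Ke^{\theta N|T\setminus L|}\big]=G\Big((1-\theta)N,\frac\rho{1-\theta}\Big),\qquad0\leq\theta<1.
\end{equation}
The exponents in \eqref{eq:gamma} come from the following estimate, which is proved in the Appendix.

\begin{Lemma}\label{lem:pareto}
Let $\rho\in(0,1)$ and $N>0$.

$(i)$ If $d=2$, then $G(N,\rho)\leq N^{-(1-\rho)}$.

$(ii)$ If $d\geq3$ and $\alpha\in(0,d-1)$, then $G(N,\rho)\leq C(d,\rho,\alpha)N^{-\alpha}$.
\end{Lemma}

\subsection{Comments and comparison with the one--parameter case}

Suppose that $\beta=0$, and choose $N=(a+b)|\xi|^2/4$. Every factor in \eqref{eq:formula} then has modulus at most
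\[
\rho_0:=\frac{b-a}{b+a}<1,
\]
so that the characteristic function of $X(T)$ is bounded by $\E[\rho_0^K]$. When $d=1$, we have $K\leq1$, and this bound does not tend to zero, in agreement with \cite{FK}. When $d\geq2$, Lemma \ref{lem:pareto} gives polynomial decay. This alone is not enough, since the decay may be very slow for $d=2$ and does not improve with $m$. We will need to use the term $e^{i\xi\cdot X(L)}$ as well.

\section{Existence of a density and Gaussian bounds}\label{sec:dens}

Throughout this section, $d\geq2$, and $S:=\zeta+X(T)$, where $\zeta$ is an arbitrary $\Fc_0$--measurable variable with values in $\R^m$.

\subsection{H\"older regularity}

\begin{Theorem}\label{thm:reg}
The law of $S$ has a density $p$, and $\|p\|_{C^\gamma(\R^m)}\leq C$ for every $\gamma\in(0,\gamma_d)$. The constant $C$ depends only on $d,m,a,b,M$ and $\gamma$.
\end{Theorem}

\begin{proof}
Fix $\gamma<\gamma'<\gamma_d$. Since $\gamma_2=2(1-\rho_0)$, Lemma \ref{lem:pareto} provides $\rho\in(\rho_0,1)$ such that $G(N,\rho)\leq CN^{-\gamma'/2}$ for all $N>0$. Choose $\rho_0<\rho_1<\rho_2<\rho$, and then $\eta\in(0,1)$ such that $2b(1+\eta)^4/(a+b)<1+\rho_1$.

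Let $\chi$ be a smooth radial function, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq1+\eta$. With $\Lambda_j:=(1+\eta)^j$, we define
\[
p_j(x):=(2\pi)^{-m}\int_{\R^m}\chi(\xi/\Lambda_j)\,\E\big[e^{i\xi\cdot(S-x)}\big]\,d\xi.
\]
We are going to prove that there is $j_0$, depending only on the data, such that
\begin{equation}\label{eq:rec}
\|p_{j+1}-p_j\|_\infty\leq C\Lambda_j^{-\gamma'}\|p_j\|_\infty,\qquad j\geq j_0.
\end{equation}
Write $\Lambda:=\Lambda_j$, and take $D=\{0\}$ and $N:=(a+b)\Lambda^2/4$.

\medskip
\emph{Step 1: a kernel estimate.} The function $\psi(\xi):=\chi(\xi/(1+\eta))-\chi(\xi)$ is supported in the annulus $1\leq|\xi|\leq(1+\eta)^2$. Proposition \ref{prop:formula}, with $Y=e^{i\xi\cdot\zeta}$, gives
\[
p_{j+1}(x)-p_j(x)=\E\big[\kappa(x-S_L)\big],\qquad S_L:=\zeta+X(L),
\]
where $\kappa$ is the random kernel
\[
\kappa(y):=\Big(\frac\Lambda{2\pi}\Big)^m\int_{\R^m}e^{-i\Lambda\xi\cdot y}\,\psi(\xi)\prod_{z\in\Pi^*}\Big(1-\frac{q_z(\Lambda\xi)}N\Big)d\xi.
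\]
On the annulus, the real part of $q_z(\Lambda\xi)/N$ lies between $2a/(a+b)=1-\rho_0$ and $2b(1+\eta)^4/(a+b)$, and its imaginary part is at most $C/\Lambda$ in absolute value. For $j\geq j_0$, each factor therefore has modulus at most $\rho_1$, and its derivatives in $\xi$ are bounded by $C$. By Leibniz's rule, the derivatives of order at most $m+1$ of the product are bounded by $C(1+K)^{m+1}\rho_1^K\leq C\rho_2^K$. Integrating by parts, we obtain
\[
|\kappa(y)|\leq C\rho_2^K\Lambda^m(1+\Lambda|y|)^{-m-1}.
\]

\emph{Step 2: concentration of $S_L$.} Let $Q:=\sup_y\P[|S-y|\leq1/\Lambda]$. Choose a Schwartz function $f\geq0$ which is at least $1$ on the unit ball, and whose Fourier transform is supported in that ball. A multiple of $|\widehat g|^2$ will do, if $g\geq0$ is a smooth bump supported in the ball of radius $1/2$. The convolutions of $\Lambda^mf(\Lambda\,\cdot)$ with the law of $S$ and with $p_j$ coincide, so that
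\[
\Lambda^mQ\leq C\|p_j\|_\infty.
\]
Now fix $\Pi$. By Lemma \ref{lem:mart} and Chebyshev's inequality, the event $|S-S_L|\leq C|T\setminus L|^{1/2}$ has probability at least $1/2$ given $\Fc_L$. Covering a ball by balls of radius $1/\Lambda$, we deduce that for every $y$,
\[
\P\big[|S_L-y|\leq1/\Lambda\,\big|\,\Pi\big]\leq2\,\P\big[|S-y|\leq1/\Lambda+C|T\setminus L|^{1/2}\,\big|\,\Pi\big]\leq C\big(1+N|T\setminus L|\big)^{m/2}Q.
\]
Let $\theta:=1-\rho_2/\rho>0$. Summing over a lattice of mesh $c/\Lambda$, we arrive at
\[
\Lambda^m\,\E\big[(1+\Lambda|x-S_L|)^{-m-1}\,\big|\,\Pi\big]\leq Ce^{\theta N|T\setminus L|}\|p_j\|_\infty.
\]

\emph{Step 3: conclusion.} By the two previous steps and \eqref{eq:tilt},
\[
\|p_{j+1}-p_j\|_\infty\leq C\,\E\big[\rho_2^Ke^{\theta N|T\setminus L|}\big]\|p_j\|_\infty=C\,G\big((1-\theta)N,\rho\big)\|p_j\|_\infty,
\]
which proves \eqref{eq:rec}. Since $\|p_{j_0}\|_\infty\leq C\Lambda_{j_0}^m$ and $\prod_j(1+C\Lambda_j^{-\gamma'})$ converges, we have $\sup_j\|p_j\|_\infty\leq C$. The Fourier transform of $p_{j+1}-p_j$ is supported in $|\xi|\leq4\Lambda_j$, so Bernstein's inequality and \eqref{eq:rec} give $\|p_{j+1}-p_j\|_{C^\gamma}\leq C\Lambda_j^{\gamma-\gamma'}$. Hence $(p_j)$ converges in $C^\gamma$, to a limit of norm at most $C$. It also converges to the law of $S$ in the sense of distributions.
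\end{proof}

\subsection{Gaussian bounds}

For the lower bound, we look for a region next to the boundary in which most pairs of points are incomparable. The integral over such a region is close to a mixture of Gaussian laws, whatever the volatility does.

\begin{Lemma}\label{lem:fill}
There are a constant $c_0>0$ and a staircase $D\supset\{z_2\leq1/2\}$, both depending only on $d,m,a,b,M$, with the following property. Let $U:=T\setminus D$ and $r:=|U|^{1/2}$. Then $r>0$, and for every $E\in\Fc_D$ of positive probability, the density of $X(U)/r$ under $\P[\,\cdot\,|E]$ is at least $c_0$ on the unit ball.
\end{Lemma}

\begin{proof}
Let $J$ be a large integer and $\delta:=2^{-J}$. We define
\[
B_n:=(1-\delta^n,1]\times(1-\delta^{J+1-n},1]\times(0,1]^{d-2},\quad n=1,\dots,J,\qquad U:=\bigcup_{n=1}^JB_n,
\]
and we let $O$ be the set of points which belong to at least two of these boxes. Each box has volume $v:=\delta^{J+1}$, and two distinct boxes intersect in volume at most $\delta v$. For large $J$, we thus have
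\[
\frac{Jv}2\leq r^2\leq Jv,\qquad|O|\leq2J\delta r^2,\qquad|B_n\setminus O|\geq\frac{r^2}{2J}.
\]
We will use repeatedly that a point lying above a point of $B_n$ belongs to $B_n$.

Let $g$ and $\varphi$ be the density and the characteristic function of $X(U)/r$ under $\P[\,\cdot\,|E]$, and put
\[
\varphi_0(\xi):=\E\Big[\exp\Big(-\int_Uq_z(\xi/r)dz\Big)\,\Big|\,E\Big].
\]
This is the characteristic function of a mixture of Gaussian laws, with covariances between $aI$ and $bI$ and means of norm at most $M$. Its density $g_0$ is bounded below on the unit ball by a constant $2c_0>0$ which does not depend on $J$. It suffices to show that $\|g-g_0\|_\infty\to0$ as $J\to\infty$, uniformly in $E$, $\sigma$ and $\beta$.

\medskip
\emph{Step 1: very high frequencies.} The event $E$ and the variable $X(U\setminus B_1)$ are $\Fc_{T\setminus B_1}$--measurable. By Remark \ref{rem:stable} and Theorem \ref{thm:reg}, applied on $B_1$, the variable $v^{-1/2}X(U)$ has under $\P[\,\cdot\,|E]$ a density bounded in $C^\alpha$, where $\alpha:=\min(1,\gamma_d)/2$. Hence $g$ exists, and $\|g\|_{C^\alpha}\leq CJ^{(m+1)/2}$. The same bound clearly holds for $g_0$.

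Let $\Lambda:=J^{(m+2)/(2\alpha)}$. Multiplying $\varphi$ and $\varphi_0$ by $\chi(\cdot/\Lambda)$ changes $g$ and $g_0$ by at most $CJ^{(m+1)/2}\Lambda^{-\alpha}=CJ^{-1/2}$ in the uniform norm. It remains to prove that
\begin{equation}\label{eq:L1}
\int_{|\xi|\leq2\Lambda}|\varphi(\xi)-\varphi_0(\xi)|\,d\xi\longrightarrow0.
\end{equation}

\emph{Step 2: intermediate frequencies.} Apply Proposition \ref{prop:formula} at the frequency $\xi/r$, with $Y=\mathds 1_E$ and $N=(a+b)|\xi|^2/(4r^2)$. If $|\xi|$ exceeds a constant $R_0$ independent of $J$, each factor has modulus at most $\rho:=(1+\rho_0)/2$, so that $|\varphi(\xi)|\leq\E[\rho^K]$. When $\Pi$ avoids $O$, each box which meets $\Pi$ contains a maximal point of its own. The sets $B_n\setminus O$ being disjoint, we get
\[
|\varphi(\xi)|\leq N|O|+\prod_{n=1}^J\Big(1-(1-\rho)\big(1-e^{-N|B_n\setminus O|}\big)\Big)\leq C|\xi|^2J2^{-J}+e^{-cJ}+e^{-c|\xi|^2}.
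\]
Moreover $|\varphi_0(\xi)|\leq e^{-a|\xi|^2/2}$, and $\Lambda$ is a power of $J$. For $R\geq R_0$, the part of the integral \eqref{eq:L1} over $|\xi|\geq R$ therefore has an upper limit at most $Ce^{-cR^2}$.

\medskip
\emph{Step 3: low frequencies.} Let $|\xi|\leq R$, and now take $N=r^{-2}$. The number $\nu$ of points of $\Pi$ is Poisson with mean $1$, and the factors $w_z:=1-r^2q_z(\xi/r)$ are bounded by a constant $C_R\geq1$. By \eqref{eq:formula} and \eqref{eq:pgf},
\[
\varphi(\xi)=\E\Big[e^{i\xi\cdot X(L\setminus D)/r}\prod_{z\in\Pi^*}w_z\,\Big|\,E\Big],\qquad\varphi_0(\xi)=\E\Big[\prod_{z\in\Pi}w_z\,\Big|\,E\Big].
\]
Let $\mathcal B$ be the event that $\Pi$ meets $O$ or has two points in the same box. Then $\P[\mathcal B]\leq2J\delta+4/J$. Outside $\mathcal B$, we have $\Pi^*=\Pi$, and $L\setminus D$ is contained in the $\nu$ occupied boxes, so that $|L\setminus D|\leq2\nu r^2/J$. By Lemma \ref{lem:mart},
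\[
|\varphi(\xi)-\varphi_0(\xi)|\leq2\,\E\big[C_R^\nu\mathds 1_{\mathcal B}\big]+CR\,\E\big[C_R^\nu(\nu/J)^{1/2}\big]\longrightarrow0.
\]
Letting $J\to\infty$, and then $R\to\infty$, proves \eqref{eq:L1}.
\end{proof}

\begin{Theorem}\label{thm:gauss}
There are constants $c,C>0$, depending only on $d,m,a,b,M$, such that
\[
c\,\E\big[e^{-C|x-\zeta|^2}\big]\leq p(x)\leq C\,\E\big[e^{-c|x-\zeta|^2}\big],\qquad x\in\R^m.
\]
In particular, for $z\in(0,\1]$ and $v:=z_1\cdots z_d$, the density $p_z$ of $X_z$ satisfies
\[
c\,v^{-m/2}e^{-C|x|^2/v}\leq p_z(x)\leq C\,v^{-m/2}e^{-c|x|^2/v}.
\]
\end{Theorem}

\begin{proof}
It is enough to treat $\zeta=0$. Indeed, applying that case under $\P[\,\cdot\,|E]$ for all $E\in\Fc_0$ bounds the joint law of $(\zeta,X(T))$ from both sides by product measures, which gives the first assertion. The second one follows from Remark \ref{rem:stable}$(ii)$.

\medskip
\emph{Upper bound.} The density $p$ is bounded in $C^\alpha$ for some $\alpha\in(0,1)$. Thus $p\geq p(x)/2$ on a ball centred at $x$, of radius $c\,p(x)^{1/\alpha}\leq1$. By \eqref{eq:tail},
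\[
c\,p(x)^{1+m/\alpha}\leq\P\big[|S|\geq|x|-1\big]\leq Ce^{-c|x|^2}.
\]

\emph{Lower bound.} Let $D$, $U$ and $r$ be given by Lemma \ref{lem:fill}. Since $S=X(D)+X(U)$ and $X(D)$ is $\Fc_D$--measurable, that lemma gives
\begin{equation}\label{eq:low}
p(x)\geq c_0r^{-m}\,\P\big[|X(D)-x|<r\big],\qquad\text{for almost every }x.
\end{equation}
The right--hand side is estimated by one--parameter arguments. Let $Y_t:=X(D\cap\{z_1\leq t\})$, and denote by $\bar A_t$ and $\bar\beta_t$ the integrals of $A$ and $\beta$ over the section of $D$ at $z_1=t$. This section has measure between $1/2$ and $1$, so that $(a/2)I\leq\bar A\leq bI$ and $|\bar\beta|\leq M$. Lemma \ref{lem:mart}, applied to the staircases $\{z_1\leq t\}$, shows that $Y$ is a continuous It\^o process in the filtration $(\Fc_{(t,1,\dots,1)})_t$, with drift $\bar\beta$ and diffusion matrix $\bar A$. By Girsanov's theorem, $Z_t:=Y_t-tx$ is a martingale under a probability measure $\Q$ such that
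\[
\E\big[(d\Q/d\P)^2\big]\leq\exp\big(2(|x|+M)^2/a\big).
\]
Let $\eps\in(0,1)$, $\ell:=mb/a$, and $h(t,y):=\tau^{-\ell}e^{-|y|^2/(a\tau)}$, where $\tau:=1-t+\eps^2$. Then
\[
\partial_th+\tfrac12{\rm Tr}\big[\bar AD^2h\big]=h\Big(\frac\ell\tau-\frac{|y|^2}{a\tau^2}+\frac{2\,y\cdot\bar Ay}{a^2\tau^2}-\frac{{\rm Tr}\,\bar A}{a\tau}\Big)\geq0.
\]
Hence $h(t,Z_t)$ is a $\Q$--submartingale, and
\[
\Q\big[|Z_1|<r\big]\geq(\eps^2/2)^\ell-e^{-r^2/(a\eps^2)}.
\]
For a small fixed $\eps$, this is a positive constant. By the Cauchy--Schwarz inequality, $\P[|Y_1-x|<r]\geq ce^{-C|x|^2}$. We conclude by \eqref{eq:low} and the continuity of $p$.
\end{proof}

\subsection{Polar sets}

\begin{Corollary}\label{cor:polar}
Let $F\subset\R^m$ have Hausdorff dimension less than $m-2d$. Then almost surely, $X_z\notin F$ for all $z\in(0,\1]$. In particular, points are polar when $m>2d$.
\end{Corollary}

\begin{proof}
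Choose $\alpha<1/2$ such that $\dim F<m-d/\alpha$. Fix $\delta>0$, and work on the event that the $\alpha$--H\"older constant of $X$ is at most $R$. If $X$ maps a point of $[\delta,1]^d$ into a ball of radius $\eps\leq1$, then it maps a point of a fixed grid of mesh $\eps^{1/\alpha}$ to within $C(1+R)\eps$ of the centre. By Theorem \ref{thm:gauss}, this has probability at most $C_{R,\delta}\,\eps^{m-d/\alpha}$. We sum over coverings of $F$, and then let $R\to\infty$ and $\delta\to0$.
\end{proof}

Nothing of the kind holds in one parameter. If the variance is $b$ in the radial direction and $a$ in the other directions, the norm of the process is a multiple of a Bessel process of dimension $1+(m-1)a/b$. It therefore hits $0$ as soon as $b/a>m-1$.

\section{Optimality of the exponents}\label{sec:opt}

In this section, $m=k=1$ and $\beta=0$.

\begin{Theorem}\label{thm:opt}
$(i)$ Let $d\geq2$ and $a<b$. There is a volatility satisfying Assumption \ref{ass} for which the density of $X(T)$ belongs to no $C^\gamma$ with $\gamma>2(d-1)$.

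$(ii)$ Let $d=2$ and $\eps>0$. If $a/b$ is small enough, there is a volatility satisfying Assumption \ref{ass} for which the density of $X(T)$ does not belong to $C^\eps$.
\end{Theorem}

We first reduce the problem to the study of one frequency at a time.

\begin{Lemma}\label{lem:mix}
Let $(\sigma^n)$ be volatilities which satisfy Assumption \ref{ass} and are progressive in the natural filtration of $W$. Let $\varphi_n$ be the characteristic function of $\int_T\sigma^n_zW(dz)$. Assume that $|\varphi_n(\lambda_n)|\geq c\lambda_n^{-\alpha}$ for some $c,\alpha>0$ and some $\lambda_n\to\infty$. Then there is a random index $\iota$, independent of $W$, such that the density corresponding to $\sigma^\iota$ belongs to no $C^\gamma$ with $\gamma>\alpha$.
\end{Lemma}

\begin{proof}
The linear forms $w\mapsto\lambda_n^\alpha\log(\lambda_n)\sum_jw_j\varphi_j(\lambda_n)$ on $\ell^1$ have unbounded norms. By the uniform boundedness principle, they are unbounded at some $w$. Passing to the positive or negative part and normalising, we may assume that $w$ is a probability vector. Let $\iota$ have law $w$, and include it in $\Fc_0$. The characteristic function $\varphi$ corresponding to $\sigma^\iota$ satisfies
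\[
\sup_n\,\lambda_n^\alpha\log(\lambda_n)\,|\varphi(\lambda_n)|=\infty.
\]
Suppose that the density $p$ is in $C^\gamma$. Take an integer $l>\gamma$, and consider the $l$--th finite difference of $p$ with step $\pi/\lambda$. It is uniformly $O(\lambda^{-\gamma})$. Using \eqref{eq:tail} outside $[-\log\lambda,\log\lambda]$, we see that its $L^1$ norm is $O(\lambda^{-\gamma}\log\lambda)$. Its Fourier transform at $\lambda$ has modulus $2^l|\varphi(\lambda)|$. Therefore $\gamma\leq\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
$(i)$ Let $\lambda$ be large, and put
\[
h:=\lambda^{-2},\qquad R:=[0,1-h]^d,\qquad B:=(1-h,1]^d,\qquad Y:=\sqrt b\,W(R).
\]
We set $\sigma=\sqrt a$ on $B$ when $\cos(\lambda Y)>0$, and $\sigma=\sqrt b$ in all other cases. By the symmetry of $Y$,
\[
\E\big[e^{i\lambda X(T)}\big]=e^{-\frac{\lambda^2b}2|T\setminus(R\cup B)|}\Big(e^{-\frac{\lambda^2bh^d}2}\,\E[\cos\lambda Y]+\big(e^{-\frac{\lambda^2ah^d}2}-e^{-\frac{\lambda^2bh^d}2}\big)\E\big[(\cos\lambda Y)^+\big]\Big).
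\]
We have $|T\setminus R|\leq dh$ and $\E[\cos\lambda Y]>0$, while $\E[(\cos\lambda Y)^+]\to1/\pi$. The characteristic function is thus at least $c\lambda^2h^d=c\lambda^{-2(d-1)}$, and Lemma \ref{lem:mix} applies.

\medskip
$(ii)$ By scaling, we may take $b=1$. We use the coordinates $(x,y):=(1-z_1,1-z_2)$, in which the past of a point consists of the points with larger coordinates. Fix a small $\eta>0$. There is $p_\eta>0$ such that any translate of a standard Gaussian variable falls within $\eta$ of $2\pi\mathbb Z$ with probability at least $p_\eta$. Choose $J$ such that $(1-p_\eta)^J\leq\eta$.

For $n\geq1$, put $\lambda^2:=J^22^{n+1}$, and for $l=1,\dots,n$, consider the pairwise disjoint rectangles
\[
P_l:=(2^{-l},2^{-l+1}]\times(2^{l-n},1],\qquad Q_l:=(2^{-l-1},2^{-l}]\times(0,2^{l-n}].
\]
The rectangle $P_l$ lies in the past of every point of $Q_l$, and the complement of $\bigcup_lP_l$ has area $(n+1)2^{-n}$. Divide $Q_l$ into $J^2$ congruent rectangles. Let $Q_l^1,\dots,Q_l^J$ be the diagonal ones, numbered so that each lies in the past of the next. Then $\lambda^2|Q_l^j|=1$. We define
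\[
\theta_l^j:=\lambda\sqrt a\,W(P_l)+\lambda W(Q_l^1\cup\dots\cup Q_l^j),\qquad\tau_l:=J\wedge\inf\big\{j\geq0:\ {\rm dist}(\theta_l^j,2\pi\mathbb Z)\leq\eta\big\}.
\]
Let $\sigma=1$ on $Q_l^j$ when $j\leq\tau_l$, and $\sigma=\sqrt a$ in all other cases. This field is progressive.

The variable $\Theta_l:=\lambda X(P_l\cup Q_l^1\cup\dots\cup Q_l^J)$ differs from $\theta_l^{\tau_l}$ by a term with second moment at most $aJ$. Besides, $\theta_l^{\tau_l}$ is within $\eta$ of $2\pi\mathbb Z$ with probability at least $1-\eta$. Hence $\E[\cos\Theta_l]\geq1-3\eta-\sqrt{aJ}$. The $\Theta_l$ depend on the noise in disjoint sets, and $\sigma$ is constant outside the union of these sets. Consequently, for small $a$,
\[
\big|\E\big[e^{i\lambda X(T)}\big]\big|\geq\big(1-3\eta-\sqrt{aJ}\big)^ne^{-aJ^2(n+1)}.
\]
If $\eta$, and then $a$, are small enough, this is at least $2^{-(n+1)\eps/4}\geq\lambda^{-\eps/2}$ for every $n$. We conclude by Lemma \ref{lem:mix}.
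\end{proof}

\section{Application to the stochastic wave equation}\label{sec:wave}

We consider the system
\[
\partial_{tt}u=\partial_{xx}u+\sigma(t,x,u)\dot W+\beta(t,x,u),\qquad t\geq0,\ x\in\R,
\]
where $u$ is $\R^m$--valued and $\dot W$ is a space--time white noise. The coefficients are Borel functions with $aI\leq\sigma\sigma^\top\leq bI$ and $|\beta|\leq M$. Let $u_0$ be the solution of the free wave equation with the given deterministic initial data, which we assume to be continuous. With $\mathcal C(t,x):=\{(s,y):0\leq s\leq t-|x-y|\}$, the mild formulation of Walsh \cite{Walsh} reads
\begin{equation}\label{eq:wave}
u(t,x)=u_0(t,x)+\frac12\int_{\mathcal C(t,x)}\sigma(s,y,u(s,y))\,W(ds,dy)+\frac12\int_{\mathcal C(t,x)}\beta(s,y,u(s,y))\,ds\,dy.
\end{equation}

\begin{Definition}
A continuous weak solution $(u,W)$ of \eqref{eq:wave} is \emph{causal} if, for every $(t,x)$, the restriction of $W$ to the open forward light cone of $(t,x)$ is independent of the restriction of $(u,W)$ to the complement of that cone.
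\end{Definition}

This is the counterpart of \eqref{eq:sheet}. For Lipschitz coefficients, the solution is causal, since Picard iteration expresses $u(t,x)$ through the noise in $\mathcal C(t,x)$.

\begin{Theorem}\label{thm:wave}
$(i)$ Let $u$ be a causal solution, $0<t\leq t_0$ and $x\in\R$. Then $u(t,x)$ has a density $p_{t,x}$, which belongs to $C^\gamma(\R^m)$ for all $\gamma<4a/(a+b)$ and satisfies
\[
\frac c{t^m}\exp\Big(-\frac{C|v-u_0(t,x)|^2}{t^2}\Big)\leq p_{t,x}(v)\leq\frac C{t^m}\exp\Big(-\frac{c|v-u_0(t,x)|^2}{t^2}\Big),\qquad v\in\R^m.
\]
The constants depend only on $m,a,b,M$ and $t_0$.

$(ii)$ If $\sigma$ takes its values in the symmetric positive definite matrices, a causal solution exists.
\end{Theorem}

\begin{proof}
We prove $(i)$ here, and $(ii)$ in the Appendix. Up to null sets, $\mathcal C(t,x)$ is the disjoint union of the two cones $\mathcal C(t/2,x\pm t/2)$ and of the square with lowest vertex $(0,x)$ and highest vertex $(t,x)$. This square has area $t^2/2$, and characteristic coordinates map it onto $T=[0,1]^2$.

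For $z$ in the square, let $\Fc_z$ be generated by $(u,W)$ outside the open forward cone of $(0,x)$ and in the backward cone of $z$. Causality gives \eqref{eq:sheet}. The simple approximations of Section \ref{sec:model} are also predictable in time, so the two notions of stochastic integral coincide. Thus
\[
\frac{2\sqrt2}t(u-u_0)(t,x)=\zeta+X(T),\qquad\zeta:=\frac{2\sqrt2}t\sum_\pm(u-u_0)\Big(\frac t2,x\pm\frac t2\Big).
\]
Here $\zeta$ is $\Fc_0$--measurable, and $X$ satisfies Assumption \ref{ass} with drift bounded by $t_0M$. By \eqref{eq:wave} and the exponential martingale inequality, $\E[e^{c|\zeta|^2}]\leq2$. The result now follows from Theorems \ref{thm:reg} and \ref{thm:gauss}.
\end{proof}

\section{Possible extensions and comparison with the literature}\label{sec:comp}

\subsection{Degenerate coefficients}

For absolute continuity alone, ellipticity is only needed near the terminal point.

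\begin{Corollary}
Let $d\geq2$ and $k\geq m$, and replace Assumption \ref{ass} by $\E[\int_T(|\sigma_z|^2+|\beta_z|)dz]<\infty$. Let $\Omega_n$ be the event that $n^{-1}I\leq A\leq nI$ and $|\beta|\leq n$ almost everywhere on $(1-1/n,1]^d$. Then the law of $X(T)$ restricted to $\bigcup_n\Omega_n$ is absolutely continuous.
\end{Corollary}

\begin{proof}
On the box $(1-1/n,1]^d$, replace $\sigma$ by the matrix $(I\ 0)$ and $\beta$ by $0$ wherever these bounds fail. The modified integral has a density, by Remark \ref{rem:stable}$(ii)$ and Theorem \ref{thm:reg}. It coincides with $X(T)$ on $\Omega_n$, by the local property of stochastic integrals.
\end{proof}

For instance, if $\sigma_z=\sigma(X_z)$ for a bounded continuous function $\sigma$, and $\beta$ is bounded, then $X(T)$ has a density on the set where $\sigma\sigma^\top$ is invertible.

\subsection{Questions which we leave open}

We do not know the best exponent when $d=2$. Our results place it between $4a/(a+b)$ and $2$ for $a<b$, and show that it tends to $0$ with $a/b$. We have not considered the endpoint $\gamma=2(d-1)$. For the wave equation, we say nothing about weak solutions which are not causal, nor about noise which is correlated in space.

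\subsection{Comparison with earlier results and methods}

\begin{itemize}
\item[$(i)$] The closest results are the Gaussian bounds of \cite{KH,DN} for hyperbolic equations with smooth coefficients. Theorem \ref{thm:gauss} gives bounds of the same form for the one--point densities, with no regularity and no Markovian structure. For $d=2$, Corollary \ref{cor:polar} recovers the critical dimension $m-4$ of \cite{DN} on the polar side. The estimates of \cite{DN} by capacities are finer, and include lower bounds on hitting probabilities.

\item[$(ii)$] The methods of \cite{FP,DR,Romito,BC,SS} need a modulus of continuity, and typically give regularity on an $L^1$ or Orlicz scale. We obtain H\"older bounds in the uniform norm in every state dimension. On the other hand, those methods apply to one--parameter and parabolic equations, and \cite{SS} covers wave equations in any space dimension, which ours does not.

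\item[$(iii)$] Several ingredients are classical. Formula \eqref{eq:pgf} is the Poisson estimator used in exact simulation \cite{BPRF}. The Gaussian barrier in Theorem \ref{thm:gauss} is a standard tool for equations in non--divergence form, and the proof of Theorem \ref{thm:wave}$(ii)$ follows Krylov's scheme \cite[Section 2.6]{Krylov}. Lemma \ref{lem:pareto}$(i)$ is a consequence of R\'enyi's theorem on records \cite{Renyi}. In Lemma \ref{lem:pareto}$(ii)$, the exponential coordinates and the localisation of the frontier near a simplex are taken from \cite{BDHT,FN}, and the merging of overlapping homothets is an old covering argument (compare \cite{GG}). We have not seen formula \eqref{eq:formula} elsewhere.
\end{itemize}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:mart}]
The drift cancels in the exponential, and contributes at most $2M^2|V|$ to the second moment, so we may assume that $\beta=0$. We approximate $\sigma\mathds 1_V$ by uniformly bounded simple fields which vanish on $D$, on grids containing the corners of $D$.

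Order the cells outside $D$ lexicographically, and let $(z,z']$ be one of them. The set $D$, the point $z$ and all the earlier cells lie in $T\setminus(z,\1]$. By \eqref{eq:sheet}, the integral over $(z,z']$ is conditionally centred Gaussian given $\Fc_{T\setminus(z,\1]}$, with covariance $\int_{(z,z']}A_y\,dy$. Successive conditioning gives the exponential identity and the conditional It\^o isometry for simple fields. The identity for purely imaginary $\xi$ bounds all exponential moments, uniformly along the approximation. We can therefore pass to the limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pareto}]
$(i)$ Let $\nu$ be the number of points of $\Pi$, and list these points by decreasing first coordinate. The maximal points are the records of the sequence of second coordinates. Given $\nu$, the events that the $j$--th term is a record are independent, with probabilities $1/j$ \cite{Renyi}. Hence
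\[
\E\big[\rho^K\,\big|\,\nu\big]=\prod_{j=1}^\nu\Big(1-\frac{1-\rho}j\Big)\leq(\nu+1)^{-(1-\rho)}.
\]
Since $\E[(\nu+1)^{-1}]\leq1/N$, Jensen's inequality gives the result.

\medskip
$(ii)$ As $G\leq1$, we may assume that $N$ is large. The change of variables $y_j:=-\log(1-z_j)$ preserves the order. It turns $\Pi$ into a Poisson process on $\R_+^d$ with intensity $Ne^{-s(y)}dy$, where $s(y):=\sum_jy_j$. Fix a small $\eps>0$, and put
\[
\ell:=\log N,\qquad w:=\ell^{1/4},\qquad h:=\ell-w,\qquad\Sigma:=\{x\in\R_+^d:\ s(x)=h\}.
\]
When $s(y)\geq h$, we let $\Delta(y):=\{x\in\Sigma:x\leq y\}$, and we call $s(y)-h$ its size. The set $y-\Delta(y)$ is contained in $\{x\in\R_+^d:s(x)=s(y)-h\}$. Thus $\Delta(y)$ covers a fraction at most $((s(y)-h)/h)^{d-1}$ of $\Sigma$. We say that $y\in\Pi$ is \emph{high} if $s(y)\geq\ell+w/\eps$, and we define
\[
H:=\sum_{y\ {\rm high}}\big(s(y)-\ell\big).
\]
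The sizes corresponding to the high points add up to at most $(1+\eps)H$.

\medskip
\emph{Step 1: two negligible events.} Let $\kappa:=d/\log(1/\rho)$. The event $\{K>\kappa\ell\}$ contributes at most $N^{-d}$ to $G(N,\rho)$.

Next, let $\mathcal E$ be the event that every point of $\Sigma$ lies below a point of $\Pi$. Rounding the coordinates of the points of $\Sigma$ up to integers produces at most $(\ell+2)^d$ lattice points. The orthant above each of them has mass at least $e^{w-d}$. Therefore
\[
\P[\mathcal E^c]\leq(\ell+2)^d\exp\big(-e^{w-d}\big)\leq N^{-d}.
\]

\emph{Step 2: a covering argument.} We claim that for large $N$, on the event $\mathcal E\cap\{K\leq\kappa\ell\}$,
\begin{equation}\label{eq:cover}
(1+\eps)H\geq\big(d-1-(d+1)\eps\big)h.
\end{equation}
Let $Z$ be the part of $\Sigma$ which is not covered by the sets $\Delta(y)$ with $y$ high. It is covered by the sets $\Delta(y)$ of the other maximal points. There are at most $\kappa\ell$ of these, each of size at most $2w/\eps$. The fraction of $\Sigma$ occupied by $Z$ is thus at most
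\[
\delta_N:=\kappa\ell\Big(\frac{2w}{\eps h}\Big)^{d-1},
\]
which tends to $0$ because $d\geq3$.

Let $\Gamma$ be the polygonal line through the vertices $he_1,\dots,he_d$ of $\Sigma$, and set $\Gamma_x:=\eps x+(1-\eps)\Gamma$ for $x\in\Sigma$. If $x$ is uniformly distributed on $\Sigma$ and $g\in\Gamma$ is fixed, then $\eps x+(1-\eps)g$ belongs to $Z$ with probability at most $\delta_N\eps^{1-d}$. By Fubini's theorem, there is $x$ for which the $\ell^1$--length of $\Gamma_x\cap Z$ is at most $2dh\delta_N\eps^{1-d}\leq\eps h$.

The set $\Gamma_x\cap Z$ is a finite union of segments, since the $\Delta(y)$ are convex. A segment of $\Sigma$ with endpoints $u$ and $v$ is contained in $\Delta(u\vee v)$, whose size is $|u-v|_1/2$. Consequently, $\Gamma_x$ is covered by finitely many closed sets of the form $\Delta(y)$, with total size at most $(1+\eps)H+\eps h$. We discard those which do not meet $\Gamma_x$.

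As long as two or more sets remain, two of them intersect, because $\Gamma_x$ is connected. If $\Delta(y)$ and $\Delta(y')$ intersect, then $s(y\wedge y')\geq h$, and so
\[
s(y\vee y')-h=s(y)+s(y')-s(y\wedge y')-h\leq\big(s(y)-h\big)+\big(s(y')-h\big).
\]
We may thus replace these two sets by $\Delta(y\vee y')$ without increasing the total size. In the end, a single set $\Delta(y^*)$ contains $\Gamma_x$. Each coordinate of $y^*$ is then at least $(1-\eps)h$, so its size is at least $(d-1-d\eps)h$. This proves \eqref{eq:cover}.

\medskip
\emph{Step 3: the tail of $H$.} The image of $\Pi$ under $y\mapsto s(y)-\ell$ is a Poisson process with intensity $e^{-t}(\ell+t)^{d-1}/(d-1)!$. Hence, for large $N$,
\[
\log\E\big[e^{(1-\eps)H}\big]\leq\int_{w/\eps}^\infty e^{-\eps t}(\ell+t)^{d-1}dt\leq C_\eps\,\ell^{d-1}e^{-w}\leq1.
\]
By Step 1, \eqref{eq:cover} and Markov's inequality,
\[
G(N,\rho)\leq2N^{-d}+\exp\Big(1-\frac{1-\eps}{1+\eps}\big(d-1-(d+1)\eps\big)h\Big).
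\]
Since $h/\log N\to1$ and $\eps$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wave}$(ii)$]
Let $\sigma_n$ and $\beta_n$ be mollifications of $\sigma$ and $\beta$ in all variables, converging almost everywhere. The constraints $\sqrt aI\leq\sigma\leq\sqrt bI$ and $|\beta|\leq M$ are convex, so they are preserved. Let $u^n$ be the corresponding strong solutions, which are causal. We identify $W$ with the continuous field $(t,x)\mapsto W(\mathcal C(t,x))$.

By Burkholder's inequality, the increments of $u^n-u_0$ over a distance $h$ are $O(h^{1/2})$ in every $L^p$, locally uniformly and uniformly in $n$. The laws of $(u^n,W)$ are therefore tight. Passing to a subsequence and using Skorokhod's representation, we obtain copies $(u^n,W^n)$ which converge locally uniformly, almost surely, to a pair $(u,W)$. Causality, and the independence of the future of $W$ from the past of $(u,W)$, are properties of the finite--dimensional distributions, and they pass to the limit.

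Fix a cone $\mathcal C=\mathcal C(t,x)$, and let $\Phi(s,y,v)$ be the Gaussian upper bound of part $(i)$. It is integrable on $\mathcal C\times\R^m$. It dominates the law of $u^n(s,y)$ for every $n$, and hence also that of $u(s,y)$. By It\^o's isometry, replacing $\sigma_n$ by a fixed $\sigma_l$ in $\int_{\mathcal C}\sigma_n(\cdot,u^n)\,dW^n$, and $\sigma$ by $\sigma_l$ in $\int_{\mathcal C}\sigma(\cdot,u)\,dW$, produces errors whose second moments are at most
\[
\int_{\mathcal C\times\R^m}|\sigma_n-\sigma_l|^2\,\Phi\qquad\text{and}\qquad\int_{\mathcal C\times\R^m}|\sigma-\sigma_l|^2\,\Phi.
\]
Both quantities tend to $0$ as $n,l\to\infty$, by dominated convergence.

For fixed $l$, the fields $\sigma_l(\cdot,u^n)$ and $\sigma_l(\cdot,u)$ have a common modulus of continuity in $L^2$. Their stochastic integrals are thus approximated by Riemann sums uniformly in $n$, and these sums converge almost surely as $n\to\infty$. It follows that $\int_{\mathcal C}\sigma_n(\cdot,u^n)\,dW^n$ converges in probability to $\int_{\mathcal C}\sigma(\cdot,u)\,dW$. The same argument applies to the drift, so that $(u,W)$ solves \eqref{eq:wave}.
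\end{proof}

\end{document}
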